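\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ques}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dis}[1]{\mathrm{Dis}(#1)}
\newcommand{\Sp}{\mathrm{Spl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\numberwithin{equation}{section}

\begin{document}

\title{Product decompositions of complete metric spaces\\ and Ulam's problem on isometric squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
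We answer, for complete metric spaces, Ulam's question whether spaces with isometric squares are isometric. We first attach to any two product decompositions of a metric space an involutive solution of the Yang--Baxter equation of multipermutation level at most~2. Its displacement group shows that the uniqueness part of de Rham's theorem holds in every complete metric space. We then construct, for each $n\geq 2$, closed convex subsets $A,B$ of $\ell^2$ such that $A^m$ is isometric to $B^m$ exactly when $n$ divides $m$. For complete spaces that are bounded or locally compact, we prove that the answer to Ulam's question is positive.
\end{abstract}

\maketitle

\section{Introduction}

Writing a space as a product is one of the basic reductions in geometry, and it has long been asked how far a product determines its factors. The \emph{product} $B\times C$ of two metric spaces carries the metric
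\[
\delta((b,c),(b',c'))^2=\delta(b,b')^2+\delta(c,c')^2 .
\]
If $X$ is isometric to $B\times C$, then $B$ and $C$ are \emph{factors} of $X$. A space with more than one point is \emph{irreducible} if in every such decomposition one of the factors is a point.

\begin{convention}
Metric spaces are non-empty and their metrics are denoted by $\delta$. Isometries are bijective, and $X\cong Y$ means that $X$ and $Y$ are isometric. Hilbert spaces are real and may have any dimension, including $0$.
\end{convention}

In Problem 77(b) of the Scottish Book \cite{SB}, Ulam asked whether $A^2\cong B^2$ implies $A\cong B$. Fournier \cite{F71} showed that it does not, by taking $A=\Q$ and $B=\sqrt2\,\Q$. His example disappears on passing to completions, and the following case was left open (see \cite{F71} and the commentary in \cite{SB}).

\begin{ques}\label{q:ulam}
Let $A$ and $B$ be complete metric spaces with $A^2\cong B^2$. Is $A\cong B$?
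\end{ques}

The question is tied to the uniqueness of decompositions. De Rham \cite{dR} proved uniqueness for complete simply connected Riemannian manifolds, and Eschenburg and Heintze \cite{EH} removed simple connectedness. Moszy\'nska \cite{M92} studied the problem for compact sets. For geodesic spaces there is the following theorem of Foertsch and Lytchak.

\begin{theorem}\cite{FL}\label{th:FL}
A geodesic metric space of finite affine rank is the product of a Euclidean space and finitely many irreducible spaces not isometric to $\R$. The fibres of this decomposition are unique up to their order.
\end{theorem}

More recently, Foertsch, Lytchak and Soultanis \cite{FLS} proved that every complete metric space is, in a unique way, the product of a Hilbert space and a space with no factor $\R$. As far as we know, the uniqueness of the further decompositions of the second factor has not been established in general, and Question~\ref{q:ulam} has not been answered.

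Our tool can be phrased in terms of the set-theoretic Yang--Baxter equation. A map $r(x,y)=(\sigma_x(y),\tau_y(x))$ of $X^2$ is a non-degenerate involutive \emph{solution} if all $\sigma_x$ and $\tau_y$ are bijections, $r^2=\id$ and
\begin{equation}\label{eq:braid}
(r\times\id)(\id\times r)(r\times\id)=(\id\times r)(r\times\id)(\id\times r).
\end{equation}
It is \emph{$2$-reductive} if $\sigma_{\sigma_y(x)}=\sigma_x$ for all $x,y$; such solutions have multipermutation level at most~$2$. Jedli\v cka and Pilitowska \cite{JP} described the indecomposable solutions of level~$2$. Their main idea is to study the differences $\sigma_x\sigma_y^{-1}$. These generate an abelian group, the \emph{displacement group}, and the structure is then read off from this group and the operators acting on it.

A similar group appears for metric spaces. Any two product decompositions of $X$ define a $2$-reductive solution on $X$, whose displacement group is trivial exactly when the decompositions commute. If $X$ is complete, this group lies in the Hilbert factor. It follows that, in a complete space with no factor $\R$, any two decompositions have a common refinement (Theorem~\ref{th:derham}). No assumption on geodesics or on dimension is needed. On the other hand, Theorem~\ref{th:FL} does not assume completeness, so it is not a special case of this result.

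Theorem~\ref{th:derham} turns Question~\ref{q:ulam} into a matching problem between two Boolean algebras of factors. We show that the answer is negative, even for closed convex subsets of $\ell^2$, and that the same holds for every exponent (Theorem~\ref{th:main}). The answer is positive for bounded spaces and for locally compact spaces (Theorem~\ref{th:roots}).

Several ingredients are borrowed. The bilinear form in Section~\ref{sec:split} goes back to Schoenberg \cite{S35}; here it is allowed to be indefinite. The description of decompositions by binary operations is taken from Chang, J\'onsson and Tarski \cite{CJT}. Regular measurable forests without measurable perfect matchings were found by Laczkovich \cite{L88} in degree~$2$ and by Kun \cite{Kun} in higher degrees. We include proofs of what we need from these works and from \cite{FLS}.

The paper has the following plan. In Section~\ref{sec:split} we describe product decompositions by linear projections. In Section~\ref{sec:dis} we study the solution defined by two decompositions and prove the uniqueness theorem. In Section~\ref{sec:constr} we construct a family of complete spaces containing pairs with isometric $n$-th powers. In Section~\ref{sec:iso} we determine which members of the family are isometric and answer Question~\ref{q:ulam}. Section~\ref{sec:pos} treats bounded and locally compact spaces.

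\section{Splittings of metric spaces}\label{sec:split}

In this section we place a metric space in a vector space on which all its product decompositions become linear.

\begin{de}
A \emph{linear model} of a metric space $X$ is a real vector space $W$ with a non-degenerate symmetric bilinear form, together with an identification of $X$ with a spanning subset of $W$, such that $0\in X$ and
\[
\langle x-y,x-y\rangle=\delta(x,y)^2\qquad\text{for all }x,y\in X.
\]
\end{de}

We put no topology on $W$. For $x\in X$ we write $|x|=\delta(x,0)$. For $x,y\in X$ we have
\begin{equation}\label{eq:polar}
2\langle x,y\rangle=|x|^2+|y|^2-\delta(x,y)^2.
\end{equation}
Hence $x\mapsto\langle x,w\rangle$ is continuous on $X$, for every $w\in W$. The triangle inequality also gives
\begin{equation}\label{eq:CS}
\langle x,y\rangle^2\leq\langle x,x\rangle\langle y,y\rangle\qquad\text{for all }x,y\in X.
\end{equation}

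\begin{lemma}\label{lem:model}
Every metric space has a linear model. If $W,W'$ are linear models of $X,X'$, then every isometry $\Phi\colon X\to X'$ has the form $\Phi(x)=\Lambda x+\Phi(0)$, for a linear isomorphism $\Lambda\colon W\to W'$ preserving the forms.
\end{lemma}

\begin{proof}
Choose $o\in X$. On the vector space with basis $X$, define a form by
\[
2\langle x,y\rangle=\delta(x,o)^2+\delta(y,o)^2-\delta(x,y)^2.
\]
Then $o$ lies in the radical and $\langle x-y,x-y\rangle=\delta(x,y)^2$. So the quotient by the radical is a linear model.

The vectors $\Phi(x)-\Phi(0)$ span $W'$, and by polarization they have the same products as the vectors $x\in X$. Since both forms are non-degenerate, the two families satisfy the same linear relations. This defines $\Lambda$.
\end{proof}

From now on, every metric space $X$ is considered inside a linear model $W=W(X)$.

\begin{de}
A \emph{splitting} of $X$ is a linear map $p\colon W\to W$ which is idempotent, is symmetric with respect to the form, and satisfies
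\[
x*_py:=px+(1-p)y\in X\qquad\text{for all }x,y\in X.
\]
The set of all splittings is denoted by $\Sp(X)$.
\end{de}

Since $px=x*_p0$, we have $pX\subseteq X$, and $p$ is determined by the operation $*_p$.

\begin{proposition}\label{prop:split}
Let $X$ be a metric space.
\begin{enumerate}
\item If $p\in\Sp(X)$, then $1-p\in\Sp(X)$ and $x\mapsto(px,(1-p)x)$ is an isometry of $X$ onto $pX\times(1-p)X$.
\item An isometry $\Phi\colon X\to X'$ induces a bijection $p\mapsto p'=\Lambda p\Lambda^{-1}$ from $\Sp(X)$ to $\Sp(X')$, and $\Phi(x*_py)=\Phi(x)*_{p'}\Phi(y)$.
\item If $X=B\times C$, there is a splitting $p$ with $(b,c)*_p(b',c')=(b,c')$.
\item If $p,q\in\Sp(X)$ commute, then $pq\in\Sp(X)$ and $pX\cong pqX\times p(1-q)X$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), the map preserves distances because $pW\perp(1-p)W$, and it sends $x*_py$ to $(px,(1-p)y)$. Item (2) follows from Lemma~\ref{lem:model}. The orthogonal sum $W(B)\oplus W(C)$ is a linear model of $B\times C$, which together with (2) gives (3). In (4), the map $pq$ is a symmetric idempotent and $x*_{pq}y=(x*_qy)*_py$. The space $pW$ is a linear model of $pX$, and we apply (1) to the restriction of $q$ to it.
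\end{proof}

Suppose that all splittings of $X$ commute. Then $\Sp(X)$ is a Boolean algebra with meet $pq$ and complement $1-p$. The splittings of $pX$ correspond to the elements below $p$. In particular, $pX$ is irreducible if and only if $p$ is an atom.

\begin{example}\label{ex:Q}
Let $X=\Q^2\subseteq\R^2$. The orthogonal projections $p$ onto the first axis and $q$ onto the diagonal are splittings which do not commute. They give Fournier's isometry $\Q\times\Q\cong\sqrt2\,\Q\times\sqrt2\,\Q$.
\end{example}

\section{Pairs of splittings and $2$-reductive solutions}\label{sec:dis}

The failure of two splittings to commute is measured by a solution of the Yang--Baxter equation.

\begin{proposition}\label{prop:sol}
Let $p,q\in\Sp(X)$ and $N=(1-p)qp$. Then
\[
\sigma_x(y)=y+Nx\qquad\text{and}\qquad\tau_y(x)=x-Ny
\]
define a $2$-reductive solution on $X$. Moreover, $N=0$ if and only if $pq=qp$.
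\end{proposition}

\begin{proof}
For $x,y,z\in X$ we have $(x*_pz)*_q(y*_pz)=y*_pz+qp(x-y)$. Therefore
\begin{equation}\label{eq:key}
z*_p\bigl((x*_pz)*_q(y*_pz)\bigr)=z+N(x-y).
\end{equation}
The left side lies in $X$. Taking $y=0$, and then $x=0$, we see that $\sigma_x$ and $\tau_x$ are mutually inverse permutations of $X$. Since $N^2=0$, we have $\sigma_{\sigma_y(x)}=\sigma_x$ and $r^2=\id$, and both sides of \eqref{eq:braid} send $(x,y,z)$ to
\[
(z+Nx+Ny,\ y+Nx-Nz,\ x-Ny-Nz).
\]
If $N=0$, then $qp=pqp$, and taking adjoints gives $pq=pqp$. The converse is clear.
\end{proof}

\subsection*{Displacement group}
The permutation $\sigma_x\sigma_y^{-1}$ is the translation by $N(x-y)$. We therefore identify the displacement group of the solution with the subgroup
\[
\dis{p,q}=\langle Nx\mid x\in X\rangle
\]
of the group $T(X)=\{w\in W\mid X+w=X\}$. It is trivial if and only if $pq=qp$. Note that $T(X)\subseteq X$, and that $|jw|=j|w|$ for $w\in T(X)$ and integers $j\geq 0$. This already proves the following.

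\begin{corollary}\label{cor:bounded}
Any two splittings of a bounded metric space commute.
\end{corollary}

For unbounded spaces we use the action of the splittings on $T(X)$.

\begin{lemma}\label{lem:T}
Let $T=T(X)$ and let $\R T$ be its linear span.
\begin{enumerate}
\item $pT\subseteq T$, for each $p\in\Sp(X)$.
\item The form is positive definite on $\R T$, and $\langle x,v\rangle^2\leq|x|^2\langle v,v\rangle$ for $x\in X$ and $v\in\R T$.
\item If $X$ is complete, then so is $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $w\in T$ and $x\in X$ we have $x\pm pw=(x\pm w)*_px\in X$.

(2) The stated inequality and $\langle v,v\rangle\geq0$ hold for $v\in T$, by \eqref{eq:CS}. By homogeneity they hold for rational combinations of elements of $T$, and by continuity in the coefficients for real combinations. If $\langle v,v\rangle=0$, then $v$ is orthogonal to $X$, so $v=0$.

(3) Let $w_j\in T$ converge to $w\in X$, and let $x\in X$. The sequence $x+w_j$ is Cauchy in $X$. Its limit has the same product with every vector of $W$ as $x+w$, so it equals $x+w$. Likewise $x-w\in X$. Hence $T$ is closed in $X$.
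\end{proof}

Let $H(X)=\{w\in W\mid\R w\subseteq T(X)\}$. This is a linear subspace of $W$ contained in $X$. It is preserved by the linear parts of isometries, and
\begin{equation}\label{eq:Hprod}
H(B\times C)=H(B)\oplus H(C).
\end{equation}
The next proposition recovers the theorem of \cite{FLS}.

\begin{proposition}\label{prop:hilbert}
Let $X$ be complete. Then $H=H(X)$ is a Hilbert space, and there is a splitting $h$ with $hX=H$ which commutes with all splittings. The factor $Y=(1-h)X$ satisfies $H(Y)=0$. Moreover, $H=0$ if and only if $X$ has no factor $\R$.
\end{proposition}

\begin{proof}
A Cauchy sequence $w_j$ in $H$ has a limit $w\in T$. For real $t$, the vectors $tw_j\in T$ converge to $tw$ in the norm of $\R T$, so $tw\in T$. Thus $H$ is a Hilbert space.

By Lemma~\ref{lem:T}(2), for every $w\in W$ the functional $\langle w,\cdot\rangle$ is bounded on $H$. So it is represented by a vector $hw\in H$. The map $h$ is a symmetric idempotent, and $x*_hy=y+h(x-y)\in X$. Every splitting $p$ preserves $H$, by Lemma~\ref{lem:T}(1). Hence $ph=hph$, and taking adjoints gives $hp=ph$. The last two claims follow from \eqref{eq:Hprod}, because a Hilbert space is its own linear model.
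\end{proof}

\begin{proposition}\label{prop:disH}
If $X$ is complete, then $\dis{p,q}\subseteq H(X)$ for all $p,q\in\Sp(X)$.
\end{proposition}

\begin{proof}
Let $N^*=pq(1-p)$ and $S=(1-p)q(1-p)$, and put
\[
R=NN^*=S-S^2.
\]
These operators preserve $T$. On the completion of $\R T$, the maps $p$ and $q$ induce orthogonal projections. There we have $0\leq S\leq1$, and hence $0\leq R\leq\frac14$.

Fix $t\in\R$. We use Kantorovich's device of rounding the coefficients of Bernstein polynomials (see \cite{Fer}). Put
\[
f_j(s)=\sum_{i=1}^j\left\lfloor t\,\frac ij\binom ji\right\rfloor s^i(1-s)^{j-i}\in\Z[s].
\]
Without the rounding, the sum equals $ts$. Since $\binom ji\geq j$ for $0<i<j$, we get
\[
|f_j(s)-ts|\leq\sum_{i=1}^js^i(1-s)^{j-i}\leq\frac1j+4^{-j}\qquad\text{for }0\leq s\leq\tfrac14.
\]
So, for $w\in T$, the vectors $f_j(R)w\in T$ converge to $tRw$. By Lemma~\ref{lem:T}(3), $tRw\in T$. As $t$ was arbitrary, $R$ maps $T$ into $H(X)$.

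Now let $x\in X$ and $w=(1-h)Nx$. Then $w\in T$ and $w\perp H(X)$. Hence $\langle N^*w,N^*w\rangle=\langle Rw,w\rangle=0$, and $N^*w=0$. Consequently
\[
\langle w,w\rangle=\langle Nx,w\rangle=\langle x,N^*w\rangle=0.
\]
Thus $w=0$, that is, $Nx\in H(X)$.
\end{proof}

\begin{theorem}\label{th:derham}
Let $X$ be a complete metric space, written as $H\times Y$ as in Proposition~\ref{prop:hilbert}. Every splitting of $X$ is the direct sum of an orthogonal projection of $H$ and a splitting of $Y$. Any two splittings of $Y$ commute, so $\Sp(Y)$ is a Boolean algebra.
\end{theorem}

\begin{proof}
The first claim holds because every splitting commutes with $h$. The space $Y$ is complete and $H(Y)=0$. So all its groups $\dis{p,q}$ are trivial, by Proposition~\ref{prop:disH}.
\end{proof}

\begin{corollary}
A complete metric space has at most one decomposition $H'\times Y_1\times\dots\times Y_k$ with $H'$ a Hilbert space and all $Y_i$ irreducible and not isometric to $\R$. More precisely, the splittings of such a decomposition, and hence its fibres, are unique up to order.
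\end{corollary}

\begin{proof}
No $Y_i$ has a factor $\R$, so $H'=H(X)$ by \eqref{eq:Hprod}. The splittings belonging to the $Y_i$ are atoms of $\Sp(Y)$ with sum $1$. Hence they are all the atoms.
\end{proof}

Example~\ref{ex:Q} shows that completeness cannot be omitted.

\section{A construction of complete metric spaces with isometric powers}\label{sec:constr}

In this section we build continuous products of trees. The trees are the components of a measurable graph.

Fix $n\geq2$. Let $(\Omega,\mu)$ be a standard Borel probability space. Let $\alpha,\beta$ be measure preserving Borel permutations of $\Omega$, all of whose cycles have length $n$, and let $\Gamma=\langle\alpha,\beta\rangle$. We form an $n$-regular bipartite graph. Its vertex set $V$ is the disjoint union of the set of $\alpha$-cycles and the set of $\beta$-cycles. Each $\omega\in\Omega$ is an edge, joining its $\alpha$-cycle $v_\alpha(\omega)$ to its $\beta$-cycle $v_\beta(\omega)$. The edges of a connected component form one $\Gamma$-orbit. We fix Borel transversals $\Omega_\alpha$ and $\Omega_\beta$ for the two kinds of cycles; they make $V$ a standard Borel space.

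\begin{de}\label{de:forest}
The system $(\Omega,\mu,\alpha,\beta)$ is a \emph{flowless $n$-forest} if
\begin{enumerate}
\item the graph has no circuits and no multiple edges;
\item every $G\in L^1(\mu)$ whose sum over almost every $\alpha$-cycle and almost every $\beta$-cycle is zero vanishes almost everywhere.
\end{enumerate}
\end{de}

\begin{example}\label{ex:circle}
The following is essentially the example of Laczkovich \cite{L88}. Let $\theta\in\R/\Z$ be irrational. Let $\Omega=\{t\in\R/\Z\mid 2t\notin\Z\theta\}$, with Lebesgue measure, and put $\alpha(t)=-t$ and $\beta(t)=\theta-t$. The rotation $\beta\alpha$ has no periodic points, which gives (1). A function $G$ as in (2) satisfies $G\circ\alpha=G\circ\beta=-G$. It is invariant under an irrational rotation, hence constant, hence zero. So this is a flowless $2$-forest.
\end{example}

Example~\ref{ex:circle} suffices for Question~\ref{q:ulam}. For general $n$ we use a version of the inverse limit construction of Kun \cite{Kun}.

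\begin{proposition}\label{prop:forest}
A flowless $n$-forest exists for every $n\geq2$.
\end{proposition}

\begin{proof}
Let $\Omega_0=\Z_n$ and $\Omega_k=\Omega_{k-1}\times\{1,\dots,2^k\}\times\Z_n$. Let $\Omega$ be the corresponding infinite product, with the uniform product measure, and let $\alpha$ add $1$ to the coordinate in $\Omega_0$. Call a subset of $\Omega$ a \emph{cylinder} if it is the preimage of a subset of some $\Omega_k$. List all cylinders, with repetitions, as $E_1,E_2,\dots$, so that the indicator $c_k$ of $E_k$ is a function on $\Omega_{k-1}$. For $(\omega,i,j)\in\Omega_k$ put
\[
a_k(\omega,i,j)=i\qquad\text{and}\qquad b_k(\omega,i,j)=i-c_k(\omega).
\]
As functions on $\Omega$, these satisfy $a_k\circ\alpha=a_k$ and
\begin{equation}\label{eq:cob}
c_k=a_k-b_k.
\end{equation}

Let $\beta_0(j)=j+1$ on $\Omega_0$, and define $\beta_k$ on $\Omega_k$ by
\[
\beta_k(\omega,i,j)=
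\begin{cases}
(\beta_{k-1}\omega,\ i+c_k(\beta_{k-1}\omega)-c_k(\omega),\ j)&\text{if }0<b_k(\omega,i,j)<2^k,\\
(\omega,\ i,\ j+1)&\text{otherwise.}
\end{cases}
\]
In both cases $b_k$ is preserved, so the same case applies along a whole orbit. By induction, $\beta_k$ is a permutation which preserves $b_1,\dots,b_k$ and has all cycles of length $n$.

The second case occurs with probability $2^{-k}$. Hence the set $\Omega'$ of points for which it occurs only finitely often has full measure. For $\omega\in\Omega'$, the images under $\beta_k$ of the truncations of $\omega$ are compatible for all large $k$. They define a point $\beta\omega$, and $b_k(\beta\omega)=b_k(\omega)$ for every $k$. So $\beta\omega\in\Omega'$, and all cycles of $\beta$ have length $n$. Extend $\beta_k$ to $\Omega$ by fixing the later coordinates. Then $\beta_k$ preserves $\mu$, and $c_l\circ\beta_k\to c_l\circ\beta$ on $\Omega'$ for each $l$. Hence $\beta$ preserves $\mu$. Removing a null set, we obtain a Borel subset of $\Omega'$ invariant under $\alpha$ and $\beta$, which we again call $\Omega$.

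Suppose that distinct edges $\omega_1,\dots,\omega_{2s}$, with $s\geq1$, form a circuit. The alternating sums of $a_k$ and of $b_k$ along it vanish. By \eqref{eq:cob}, $\sum_i(-1)^ic_k(\omega_i)=0$ for all $k$. This fails for a cylinder containing exactly one of these edges, which proves (1). If $G$ is as in (2), then $\int Ga_k\,d\mu=\int Gb_k\,d\mu=0$. So $G$ has integral zero over every cylinder, and $G=0$ almost everywhere.
\end{proof}

Until the end of Section~\ref{sec:iso} we fix a flowless $n$-forest. Let $\{E_1,E_2,\dots\}$ be a countable algebra of Borel sets which separates the points of $\Omega$. Give the edge $\omega$ the length
\[
\ell(\omega)=\exp\Bigl(\sum_{k\geq1}4^{-k}1_{E_k}(\omega)\Bigr)\in[1,2].
\]
Let $\rho$ denote the resulting path metric on the vertex set of each component.

\begin{lemma}\label{lem:rigid}
Let $\psi$ be a bijection between the vertex sets of two components which multiplies $\rho$ by a constant $c>0$. Then the components coincide, $c=1$ and $\psi=\id$.
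\end{lemma}

\begin{proof}
The map $\psi$ preserves betweenness, so it sends edges to edges. Let $\omega\neq\omega'$ be edges with images $\eta,\eta'$. Then $\ell(\eta)\ell(\omega')=\ell(\eta')\ell(\omega)$. Comparing the digits of the logarithms in base $4$, we obtain
\[
1_{E_k}(\eta)+1_{E_k}(\omega')=1_{E_k}(\eta')+1_{E_k}(\omega)\qquad\text{for all }k.
\]
Choose $E_k$ whose intersection with $\{\omega,\omega',\eta,\eta'\}$ is $\{\omega\}$. The equality then forces $\eta=\omega$. So $\psi$ fixes every edge. Since $n\geq2$, it fixes every vertex.
\end{proof}

Let $(U,\nu)$ be a standard Borel space with a finite measure, and let $e\colon U\to\Omega$ be a Borel map. A \emph{section} is a Borel map $f\colon U\to V$ such that $f(u)$ lies in the component of $e(u)$ and
\[
\int_U\rho(v_\alpha e(u),f(u))\,d\nu(u)<\infty.
\]
Sections which agree almost everywhere are identified. We denote the set of sections by $\cL(U,e)$ and put
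\[
\delta(f,g)^2=\int_U\rho(f(u),g(u))\,d\nu(u).
\]
If $U\subseteq\Omega$, with the measure $\mu$ and the inclusion map, we write $\cL(U)$. The countably many sections $v_\alpha\gamma e$ and $v_\beta\gamma e$, for $\gamma\in\Gamma$, will be called \emph{basic}. Their values at $u$ exhaust the vertices of the component of $e(u)$.

\begin{theorem}\label{th:constr}
Each $\cL(U,e)$ is a complete metric space with no factor $\R$. Moreover,
\[
\cL(\Omega_\alpha)^n\cong\cL(\Omega)\cong\cL(\Omega_\beta)^n.
\]
\end{theorem}

\begin{proof}
The function $\delta^2$ is a metric. Hence so is $\delta$, and $\R$ does not embed isometrically in $\cL(U,e)$. A Cauchy sequence has a subsequence with $\sum_j\delta(f_j,f_{j+1})^2<\infty$. Distinct vertices are at distance at least $1$, so $f_j(u)$ is eventually constant for almost every $u$. By Fatou's lemma, the pointwise limit is a section and is the limit of the sequence.

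Clearly $\cL$ turns finite disjoint unions into products, and $\cL(U,\gamma e)=\cL(U,e)$ for $\gamma\in\Gamma$. The set $\Omega$ is the disjoint union of the $n$ sets $\alpha^j\Omega_\alpha$, and
\[
\cL(\alpha^j\Omega_\alpha)\cong\cL(\Omega_\alpha,\alpha^j)=\cL(\Omega_\alpha).
\]
The same argument applies to $\beta$.
\end{proof}

\section{Isometries}\label{sec:iso}

We now decide when two of the spaces $\cL(U,e)$ are isometric. A Borel set $E\subseteq U$ gives a decomposition $\cL(E,e)\times\cL(U\setminus E,e)$, and hence a splitting $p_E$. The corresponding section $f*_Eg$ equals $f$ on $E$ and $g$ elsewhere. There are no other splittings.

\begin{proposition}\label{prop:malg}
The map $E\mapsto p_E$ is an isomorphism from the Boolean algebra of Borel subsets of $U$ modulo null sets onto $\Sp(\cL(U,e))$.
\end{proposition}

\begin{proof}
By Theorems~\ref{th:derham} and~\ref{th:constr}, all splittings commute. The map is a Boolean homomorphism. It is injective because the sections $f_0=v_\alpha e$ and $g_0=v_\beta e$ differ everywhere.

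Let $p$ be any splitting and let $f,g$ be sections. Put $s=f*_pg$ and $s'=g*_pf$. The points $f,s,g,s'$ form a rectangle in a product. So, for the metric $\delta^2$, both $s$ and $s'$ lie between $f$ and $g$, and both $f$ and $g$ lie between $s$ and $s'$. The same then holds for their values at almost every $u$. In a tree this means that
\begin{equation}\label{eq:rect}
\{s(u),s'(u)\}=\{f(u),g(u)\}\qquad\text{for almost every }u.
\end{equation}

Suppose that a splitting $q$ satisfies $q(f_0-g_0)=0$. For every section $f$ we then have $f_0*_q(f*_qg_0)=g_0$. Since $f_0$ and $g_0$ differ everywhere, \eqref{eq:rect} gives $f*_qg_0=g_0$. Thus $q(f-g_0)=0$ for all $f$, and $q=0$.

By \eqref{eq:rect}, there is a set $E$ with $f_0*_pg_0=f_0*_Eg_0$, that is, $p(f_0-g_0)=p_E(f_0-g_0)$. The splittings $(1-p_E)p$ and $(1-p)p_E$ annihilate $f_0-g_0$, so both are zero. Hence $p=p_E$.
\end{proof}

We shall use the point realization theorem \cite[Section 15]{Kec}. For two standard Borel spaces with finite measures, it says that every isomorphism between their algebras of Borel sets modulo null sets is induced by a Borel bijection between conull sets, which preserves null sets in both directions.

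\begin{theorem}\label{th:iso}
The spaces $\cL(U,e)$ and $\cL(U',e')$ are isometric if and only if there is a measure preserving Borel bijection $\varphi$, between conull subsets of $U$ and $U'$, such that $v_\beta e'\varphi\in\cL(U,e)$.
\end{theorem}

\begin{proof}
``$\Rightarrow$'' Let $\Phi$ be an isometry. By Propositions~\ref{prop:split}(2) and~\ref{prop:malg}, it induces an isomorphism of the algebras of Borel sets modulo null sets. Let $\varphi$ realize this isomorphism, and identify $U'$ with $U$ by means of $\varphi$. Then $d\nu'=c\,d\nu$ for a positive function $c$, and $\Phi(f*_Eg)=\Phi f*_E\Phi g$ for all $f,g,E$. Computing the distance from $f*_Eg$ to $g$, we obtain
\[
\int_E\rho(f,g)\,d\nu=\int_E\rho(\Phi f,\Phi g)\,c\,d\nu\qquad\text{for all }E.
\]
So $\rho(f,g)=c\,\rho(\Phi f,\Phi g)$ almost everywhere.

Let $F$ consist of the basic sections of $\cL(U,e)$ and the preimages under $\Phi$ of the basic sections of $\cL(U',e')$. The set $F$ is countable. Hence, for almost every $u$, the rule $f(u)\mapsto(\Phi f)(u)$, with $f\in F$, is a well-defined bijection from the component of $e(u)$ onto that of $e'(u)$, and it multiplies $\rho$ by $1/c(u)$. By Lemma~\ref{lem:rigid}, $c=1$ and $\Phi f=f$ almost everywhere, for $f\in F$. Thus $\varphi$ preserves the measure and $v_\beta e'=\Phi^{-1}(v_\beta e')\in\cL(U,e)$.

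``$\Leftarrow$'' The map $f\mapsto f\varphi$ is an isometry of $\cL(U',e')$ onto $\cL(U,e)$.
\end{proof}

\begin{corollary}\label{cor:powers}
For $m\geq1$, we have $\cL(\Omega_\alpha)^m\cong\cL(\Omega_\beta)^m$ if and only if $n$ divides $m$.
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem~\ref{th:constr}. Conversely, suppose that the powers are isometric. Apply Theorem~\ref{th:iso} to $U=\Omega_\alpha\times\{1,\dots,m\}$ and $U'=\Omega_\beta\times\{1,\dots,m\}$, with $e,e'$ the projections. Let $P_u$ be the directed path from $v_\alpha e(u)$ to $v_\beta e'\varphi(u)$; we ignore the null set where it is undefined. Its number of edges $|P_u|$ is an integrable function of $u$. Exactly $m$ paths start at almost every $\alpha$-cycle, and exactly $m$ paths end at almost every $\beta$-cycle.

Since $\Gamma$ is countable and preserves $\mu$, every Borel function $J\geq0$ on $\Omega^2$ satisfies the mass transport identity
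\[
\int\sum_{\eta\in\Gamma\omega}J(\omega,\eta)\,d\mu(\omega)=\int\sum_{\omega\in\Gamma\eta}J(\omega,\eta)\,d\mu(\eta).
\]
Take $J(\omega,\eta)=|\{i\mid\eta\in P_{(\omega,i)}\}|$ for $\omega\in\Omega_\alpha$, and $J(\omega,\eta)=0$ otherwise. We get
\[
\int_\Omega|\{u\mid\eta\in P_u\}|\,d\mu(\eta)=\int_U|P_u|\,d\nu(u)<\infty.
\]
Let $G(\eta)$ be the number of paths which cross $\eta$ from $v_\alpha(\eta)$ to $v_\beta(\eta)$, minus the number which cross it in the other direction. Then $G$ is integrable and integer valued. A path passing through a vertex contributes zero to the sum of $G$ over the edges at that vertex. Hence this sum is $m$ at almost every vertex of either kind. By Definition~\ref{de:forest}(2), $G-\frac mn=0$ almost everywhere. So $\frac mn$ is an integer.
\end{proof}

\subsection*{Convex sets}
Corollary~\ref{cor:powers} already answers Question~\ref{q:ulam}. To obtain convex examples, we represent $\cL(U,e)$ as a set of extreme points.

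Every edge divides the vertices of its component into two \emph{half-trees}. The \emph{branches} at a vertex $v$ are the $n$ half-trees which belong to the edges at $v$ and do not contain $v$. A \emph{distribution} on a component assigns to every half-tree a mass in $[0,1]$, so that complementary half-trees have total mass $1$ and the branches at each vertex have total mass at most $1$. We regard a distribution as a function on edges, whose value at $\eta$ is the mass of the half-tree of $\eta$ containing $v_\beta(\eta)$. A vertex $x$ defines the distribution $\chi_x$ which gives mass $1$ to the half-trees containing $x$. Note that
\begin{equation}\label{eq:chi}
\sum_\eta\ell(\eta)\,(\chi_x(\eta)-\chi_y(\eta))^2=\rho(x,y).
\end{equation}

Equip $Z=\{(u,\eta)\mid u\in U,\ \eta\in\Gamma e(u)\}$ with the $\sigma$-finite measure whose integral is $\int_U\sum_\eta\ell(\eta)\xi(u,\eta)\,d\nu(u)$. The Hilbert space $L^2(Z)$ is separable. For a section $f$, put $\chi_f(u,\eta)=\chi_{f(u)}(\eta)$, and let $f_0=v_\alpha e$. Define $\cK(U,e)$ to be the set of Borel functions $\xi\in\chi_{f_0}+L^2(Z)$ such that $\xi(u,\cdot)$ is a distribution for almost every $u$. This is a closed convex subset of an affine Hilbert space. By \eqref{eq:chi}, the map $f\mapsto\chi_f$ embeds $\cL(U,e)$ isometrically in $\cK(U,e)$, and $\cK(U,e)$ does not change if $f_0$ is replaced by another section.

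\begin{lemma}\label{lem:extreme}
The extreme points of $\cK(U,e)$ are exactly the functions $\chi_f$ with $f\in\cL(U,e)$.
\end{lemma}

\begin{proof}
The functions $\chi_f$ take only the values $0$ and $1$, so they are extreme.

Let $\xi\in\cK(U,e)$ take only these two values. For fixed $u$, direct every edge towards its half-tree of mass $1$. Every vertex has at most one outgoing edge. For almost every $u$, only finitely many edges point away from $f_0(u)$. Following the arrows from $f_0(u)$, we therefore reach a vertex $f(u)$ with no outgoing edge. By induction on the distance from $f(u)$, all edges point towards $f(u)$. So $\xi=\chi_f$, and $f$ is a section by \eqref{eq:chi}.

Now let $\xi\in\cK(U,e)$ take other values on a set of positive measure. Then there are $\gamma\in\Gamma$, $\varepsilon>0$ and a set $E\subseteq U$ of positive measure such that $t=\xi(u,\gamma e(u))$ lies in $[\varepsilon,1-\varepsilon]$ for $u\in E$. For such $u$, let $S_1$ and $S_0$ be the half-trees of $\gamma e(u)$, of masses $t$ and $1-t$. Multiply the masses of the half-trees contained in $S_1$ by $1\pm\varepsilon/t$, and those of the half-trees contained in $S_0$ by $1\mp\varepsilon/(1-t)$. All other half-trees are complements of these, and we adjust their masses accordingly.

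The condition at a vertex $v\in S_i$ says that the $n-1$ branches at $v$ which lie in $S_i$ have total mass at most that of the complement of the remaining branch. All these half-trees lie in $S_i$, so the condition is preserved. It also shows that their masses stay between $0$ and the new mass of $S_i$, which is at most $1$. We thus obtain two distributions $\xi^\pm(u,\cdot)$. Put $\xi^\pm(u,\cdot)=\xi(u,\cdot)$ for $u\notin E$. For the section $g=v_\alpha\gamma e$ we have $|\xi^\pm-\xi|\leq|\xi-\chi_g|$ pointwise, so $\xi^\pm\in\cK(U,e)$. Since $\xi^+\neq\xi^-$ and $\xi=\frac12(\xi^++\xi^-)$, the point $\xi$ is not extreme.
\end{proof}

\begin{theorem}\label{th:main}
For every $n\geq2$ there are closed convex subsets $A,B$ of $\ell^2$ such that $A^m\cong B^m$ if and only if $n$ divides $m$. In particular, there are non-isometric complete separable geodesic spaces with isometric squares.
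\end{theorem}

\begin{proof}
Take a flowless $n$-forest and put $A=\cK(\Omega_\alpha)$ and $B=\cK(\Omega_\beta)$. The construction $\cK$ turns finite disjoint unions into products, and $\cK(U,\gamma e)=\cK(U,e)$ for $\gamma\in\Gamma$. As in Theorem~\ref{th:constr}, we get $A^n\cong\cK(\Omega)\cong B^n$.

An isometry between convex subsets of Hilbert spaces preserves midpoints, and hence extreme points. By Lemma~\ref{lem:extreme}, $A^m\cong B^m$ therefore implies $\cL(\Omega_\alpha)^m\cong\cL(\Omega_\beta)^m$. Then $n$ divides $m$, by Corollary~\ref{cor:powers}.
\end{proof}

\section{Bounded and locally compact spaces}\label{sec:pos}

We finally show that a complete counterexample can be neither bounded nor locally compact. Two splittings are \emph{orthogonal} if their product is zero.

\begin{lemma}\label{lem:sup}
Let $X$ be complete with no factor $\R$. Every family $(p_i)_{i\in I}$ of pairwise orthogonal splittings has a supremum $p$ in $\Sp(X)$. The map $x\mapsto(p_ix)_{i\in I}$ is an isometry of $pX$ onto the $\ell^2$-product
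\[
\Bigl\{(x_i)\in\prod_{i\in I}p_iX\Bigm|\sum_i|x_i|^2<\infty\Bigr\},\qquad\delta((x_i),(y_i))^2=\sum_i\delta(x_i,y_i)^2.
\]
\end{lemma}

\begin{proof}
For finite $F\subseteq I$, let $p_F=\sum_{i\in F}p_i$. For $x,y\in X$ we have
\begin{equation}\label{eq:bessel}
\sum_{i\in F}\delta(p_ix,p_iy)^2=\delta(p_Fx,p_Fy)^2\leq\delta(x,y)^2.
\end{equation}
So the net $y+p_F(x-y)$ is Cauchy in $X$. Put $px=\lim p_Fx$ for $x\in X$. By non-degeneracy, $p$ extends to a linear map with $\langle pw,w'\rangle=\lim\langle p_Fw,w'\rangle$ for all $w,w'\in W$. The limit of the net above is then $y+p(x-y)$, which therefore lies in $X$. The map $p$ is symmetric and $pp_F=p_F$. Hence $p_Fp=p_F$ and $p^2=p$. So $p$ is a splitting above all $p_i$. If $q$ is another one, then $p_F(1-q)=0$ for all $F$, and so $p(1-q)=0$.

Passing to the limit in \eqref{eq:bessel}, we see that the map in the statement preserves distances. If $\sum|x_i|^2<\infty$, then the finite sums of the $x_i$ form a Cauchy net in $pX$. Its limit $x$ satisfies $p_ix=x_i$ for all $i$.
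\end{proof}

A Boolean algebra in which all orthogonal families have suprema is complete, so $\Sp(X)$ is complete for such $X$.

\begin{proposition}\label{prop:atomic}
Let $X$ be complete and locally compact, with no factor $\R$. Then the supremum of the atoms of $\Sp(X)$ is $1$. Thus $X$ is an $\ell^2$-product of irreducible spaces.
\end{proposition}

\begin{proof}
Otherwise there is a splitting $q\neq0$ with no atom below it. Choose $0\neq x\in qX$. By Lemma~\ref{lem:sup}, $\kappa(p)=|px|^2$ is a finite, completely additive measure on $\Sp(X)$. After removing from $q$ the supremum of a maximal orthogonal family of null elements below $q$, we may assume that $\kappa$ is strictly positive below $q$. It is then a non-atomic measure, so each element below $q$ can be divided into two parts of equal measure.

Given $\varepsilon>0$, repeated halving yields $q_0\leq q$ with $0<\kappa(q_0)<\varepsilon^2$. It also yields $p_1,p_2,\ldots\leq q_0$ whose pairwise symmetric differences have measure $\kappa(q_0)/2$. The points $p_jx$ lie within $\varepsilon$ of $0$, and $\delta(p_jx,p_kx)^2=\kappa(q_0)/2$ for $j\neq k$. So $0$ has no compact neighbourhood, a contradiction.
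\end{proof}

\begin{theorem}\label{th:roots}
Let $A$ be a complete metric space which is bounded or locally compact. If $A^n\cong B^n$ for some $n\geq1$, then $A\cong B$.
\end{theorem}

\begin{proof}
The space $B$ is a factor of $A^n$, so it satisfies the same assumptions as $A$.

\smallskip\noindent
{\bf Case 1.} Let $A$ be locally compact. By \eqref{eq:Hprod} and Proposition~\ref{prop:hilbert}, the Hilbert factors of $A$ and $B$ have the same finite dimension, and the complementary factors have isometric $n$-th powers. So we may assume that $A$ and $B$ have no factor $\R$.

The atoms of $\Sp(A^n)=\Sp(A)^n$ are the pairs $(p,i)$, with $p$ an atom of $\Sp(A)$ and $1\leq i\leq n$, and similarly for $B$. An isometry $\Phi\colon A^n\to B^n$ induces a bijection between these two sets of pairs. Join $p$ to $q$ by an edge labelled $(i,j)$ whenever $(p,i)$ is sent to $(q,j)$. This gives an $n$-regular bipartite multigraph. Every such multigraph, finite or infinite, has a perfect matching \cite{KV}; fix one.

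Let $p_{ij}\in\Sp(A)$ and $q_{ij}\in\Sp(B)$ be the suprema of the atoms matched by edges labelled $(i,j)$. The Boolean isomorphism induced by $\Phi$ preserves suprema, so $p_{ij}A\cong q_{ij}B$. By Proposition~\ref{prop:atomic}, the $p_{ij}$ are pairwise orthogonal with sum $1$, and so are the $q_{ij}$. Hence
\[
A\cong\prod_{i,j}p_{ij}A\cong\prod_{i,j}q_{ij}B\cong B.
\]

\smallskip\noindent
{\bf Case 2.} Let $A$ be bounded. The squared diameter $\Delta$ is additive on products. By Zorn's lemma, choose a maximal family of pairs $(p_i,q_i)$ of non-zero splittings of $A$ and $B$ such that the $p_i$ are pairwise orthogonal, the $q_i$ are pairwise orthogonal, and $p_iA\cong q_iB$. Let $p$ and $q$ be the two suprema. Since $\sum\Delta(p_iA)\leq\Delta(A)$, the $\ell^2$-products in Lemma~\ref{lem:sup} are full Cartesian products. Therefore $pA\cong qB$.

Call two spaces \emph{coprime} if they have no isometric factors with more than one point. By maximality, $A_1=(1-p)A$ and $B_1=(1-q)B$ are coprime. For a bounded space $X$, put
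\[
s(X)=\sup\{\Delta(F)\mid F\text{ is a factor of }X\text{ coprime to }B_1\}.
\]
By Corollary~\ref{cor:bounded}, every factor of $X\times X'$ is the product of a factor of $X$ and a factor of $X'$. For the same reason, a product of two bounded spaces is coprime to $B_1$ exactly when both of them are. So $s(X\times X')=s(X)+s(X')$.

Now $A^n\cong B^n$ gives $s(A)=s(B)$. Subtracting $s(pA)=s(qB)$, we obtain
\[
\Delta(A_1)=s(A_1)=s(B_1)=0.
\]
So $A_1$ is a point, and by symmetry so is $B_1$. Hence $A\cong pA\cong qB\cong B$.
\end{proof}

For any two spaces $A$ and $B$, the exponents $m$ with $A^m\cong B^m$ are closed under addition. In all our examples they are the multiples of one number. We do not know whether other sets of exponents occur, and the first case to decide is the following.

\begin{ques}
Let $A$ and $B$ be complete metric spaces with $A^2\cong B^2$ and $A^3\cong B^3$. Is $A\cong B$?
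\end{ques}

\end{document}
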